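\documentclass[11pt,a4paper]{amsbook}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{chapter}
\numberwithin{section}{chapter}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ox}{\mathsf{x}}
\newcommand{\oy}{\mathsf{y}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HMt}{\check{\mathit{HM}}}
\newcommand{\HSt}{\check{\mathit{HS}}}
\newcommand{\HMIt}{\check{\mathit{HMI}}}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
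\newtheorem{lemma}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[teor]{Definition}

\begin{document}
\title{A natural isomorphism between Heegaard Floer and monopole Floer homology for rational homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for rational homology three-spheres and with coefficients in the field with two elements, there is a unique isomorphism between Heegaard Floer homology and monopole Floer homology which commutes with the maps induced by all cobordisms with $b_1=0$. Uniqueness forces it to intertwine the conjugation symmetries of the two theories. As a consequence, the involutive correction terms of Hendricks and Manolescu are monopole invariants, and they are bounded by the invariants $\alpha$ and $\gamma$ of $\Pin$-monopole Floer homology.
\end{abstract}

\maketitle
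\tableofcontents

\chapter*{Introduction}

This work has two goals. We first prove that on rational homology spheres Heegaard Floer homology and monopole Floer homology are isomorphic as functors, and in exactly one way. We then use uniqueness to identify the conjugation symmetry of the monopole equations, from which Lin builds $\Pin$-monopole Floer homology (\cite{Lin1}), with the conjugation symmetry of Heegaard diagrams. All Floer groups have coefficients in $\FF$, the field with two elements.

\vspace{0.5cm}
\textbf{The comparison problem. }The groups $\HF^+(Y,\s)$ of Ozsv\'ath and Szab\'o and $\HMt(Y,\s)$ of Kronheimer and Mrowka are isomorphic. This was proved by Kutluhan, Lee and Taubes (\cite{KLT}), and by Colin, Ghiggini and Honda (\cite{CGH}) in combination with work of Taubes (\cite{Tau}). Both isomorphisms are constructed from auxiliary data, and it has remained open whether some isomorphism commutes with the maps induced by cobordisms, or by diffeomorphisms. See \cite{Zem1} for a discussion and \cite{Iid} for a recent instance of the difficulty. Arguments that use these maps are therefore carried out separately in the two theories, as in the work on corks in \cite{LRS} and \cite{DHM}. Our main result is the following.

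\begin{main}\label{main}
For each rational homology sphere $Y$ and spin$^c$ structure $\s$ there is an isomorphism of absolutely graded $\FF[U]$-modules
\[
\Psi_{Y,\s}:\HF^+(Y,\s)\rightarrow\HMt(Y,\s)
\]
such that for every connected spin$^c$ cobordism $(W,\ft):(Y_0,\s_0)\to(Y_1,\s_1)$ between rational homology spheres with $b_1(W)=0$ we have
\[
\Psi_{Y_1,\s_1}\circ\HF^+(W,\ft)=\HMt(W,\ft)\circ\Psi_{Y_0,\s_0}.
\]
There is only one such family of isomorphisms.
\end{main}

No assumption is made on the intersection form of $W$. The theorem covers mapping cylinders, homology cobordisms, simply connected cobordisms, and all two-handle attachments between rational homology spheres.

The lack of such a comparison has been felt especially in the study of the homology cobordism group. Manolescu's disproof of the Triangulation conjecture (\cite{Man}) and Lin's Morse-theoretic approach to it (\cite{Lin1}) exploit the conjugation symmetry $\jmath$ of the monopole equations, which leads to numerical invariants $\alpha\geq\beta\geq\gamma$. Hendricks and Manolescu (\cite{HM}) used the conjugation symmetry $\iota$ of Heegaard diagrams to define involutive Heegaard Floer homology $\mathit{HFI}^+$ and correction terms $\underline d\leq\bar d$, and conjectured that their theory agrees with its Seiberg-Witten counterpart. Much of the later progress, for example \cite{DHST}, relies on $\iota$. The counterpart in the monopole setting is the group $\HMIt$ of \cite{Lin2}.

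\begin{main}\label{invol}
For every rational homology sphere $Y$ we have $\Psi\circ\iota_*=\jmath_*\circ\Psi$. If $\s$ is self-conjugate, then $\mathit{HFI}^+(Y,\s)$ and $\HMIt(Y,\s)$ are isomorphic as graded $\FF[Q]/(Q^2)$-modules, the two theories have the same involutive correction terms, and
\[
2\gamma(Y,\s)\leq\underline d(Y,\s)\leq\bar d(Y,\s)\leq2\alpha(Y,\s),
\]
where $\alpha$ and $\gamma$ are the invariants defined in \cite{Lin1}.
\end{main}

We do not treat manifolds or cobordisms with $b_1>0$, or integer coefficients, and we do not claim that $\Psi$ is one of the isomorphisms constructed in the works cited above. Our results are at the level of homology, so they leave open the extension problem for the action of $U$ on the involutive groups.

\vspace{0.5cm}
\textbf{An overview of the proof. }The known isomorphisms enter only through the fact that the graded modules are abstractly isomorphic. We apply this fact to a large supply of auxiliary manifolds.

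Two points on a Heegaard surface determine two subcomplexes $C_a,C_b$ of $C=\mathit{CF}^\infty$, and a knot. By Ozsv\'ath-Szab\'o and Rasmussen (\cite{OSknot}, \cite{Ras}, \cite{OSrat}), the large positive and large negative surgeries on this knot have Floer complexes $C/(C_a\cap C_b)$ and $C/(C_a+C_b)$. The new Heegaard diagrams have the same generators in the relevant spin$^c$ structure, so the construction can be iterated. Together with the nice diagrams of Sarkar and Wang (\cite{SW}), this realizes subcomplexes of $C$ by rational homology spheres, one generator at a time.

The monopole Floer groups of these manifolds form a functor on the lattice of subcomplexes. This functor has a Mayer-Vietoris property, and its values have the same dimensions as those of $B\mapsto H_*(C/B)$. We deduce that the two functors are isomorphic from the classical fact that a configuration of vectors over $\FF$ is determined by its matroid. The same auxiliary manifolds supply enough linear functionals to make the isomorphism unique.

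The strategy of combining the known isomorphisms with formal properties has a precedent in Baldwin and Sivek's comparison of contact invariants (\cite{BS}). Our analysis of a two-handle is modelled on the mapping cone formula of \cite{OSint} and \cite{OSrat}. Li and Ye (\cite{LY}) derived such a formula in instanton homology from exact triangles.

\vspace{0.5cm}
\textbf{Plan of the work. }Chapter 1 lists the results we quote and fixes notation. In Chapter 2 we compute the kernel of the map induced by a two-handle, and show that certain maps are isomorphisms in monopole Floer homology whenever they are in Heegaard Floer homology. In Chapter 3 we construct and identify the functor on subcomplexes. Chapter 4 contains the proofs of the two theorems.

\chapter{Basic setup}

This chapter collects the background. Three-manifolds are closed, connected and oriented, and cobordisms are connected. We write $F=\HF^+$ and $G=\HMt$. The letter $E$ stands for either theory, and $E(Y)$ is the sum over all spin$^c$ structures.

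\section{Formal properties}

We use the following properties.
\begin{itemize}
\item[(P1)] A spin$^c$ cobordism induces a map $E(W,\ft)$ of $\FF[U]$-modules, which depends only on its diffeomorphism type relative to the boundary. Products induce the identity. The composite of two maps is the sum of the maps of all spin$^c$ structures on the composite cobordism which restrict to the given ones. For fixed $W$ and $x$, only finitely many $E(W,\ft)x$ are non-zero.
\item[(P2)] Between rational homology spheres, $E(W,\ft)$ has degree $(c_1(\ft)^2-2\chi(W)-3\sigma(W))/4$.
\item[(P3)] Blowing up $W$, with $c_1$ evaluating to the odd integer $m$ on the exceptional class, multiplies the map by $U^{(m^2-1)/8}$.
\item[(P4)] For a rational homology sphere, the image of a large power of $U$ in $E(Y,\s)$ is isomorphic to $\FF[U,U^{-1}]/U\FF[U]$ and has finite codimension. We call it the \textit{tower}. A negative definite cobordism with $b_1=0$ between rational homology spheres maps the tower onto the tower.
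\item[(P5)] Two consecutive cobordisms in a surgery triad, with maps summed over all spin$^c$ structures, give a sequence which is exact in the middle.
\item[(P6)] The $\FF[U]$-modules $F(Y,\s)$ and $G(Y,\s)$ are isomorphic. For rational homology spheres they are isomorphic as absolutely graded modules.
\end{itemize}
For $F$, properties (P1)--(P5) are in \cite{OSprop}, \cite{OStri}, \cite{OSgr}, \cite{JTZ} and \cite{Zem1}. By Corollary F of \cite{Zem1}, the groups and maps do not depend on basepoints or on paths between them. For $G$, see \cite{KM} and Section 2 of \cite{KMOS}. Property (P6) is the theorem of \cite{KLT}, or of \cite{CGH} and \cite{Tau}. The absolute gradings are compared in \cite{HR}, \cite{Ram} and \cite{CG}.

On each $E(Y,\s)$ the action of $U$ is locally nilpotent with finite dimensional kernel. Looking at the kernels of the powers of $U$, we get a useful principle:
\begin{itemize}
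\item[(P7)] An injection, or a split surjection, between two such modules which are abstractly isomorphic is an isomorphism.
\end{itemize}

A spin$^c$ cobordism is \textit{elementary} if it consists of one two-handle and both ends are rational homology spheres. It is an \textit{equivalence} if it is elementary and induces an isomorphism in both theories.

\section{Knots and relations}

Let $K$ be an oriented knot in a rational homology sphere $Y$. We label framings by their rational self-linking numbers $r$, which form a coset of $\Z$ in $\Q$. Let $W_r:Y\to Y_r$ be the two-handle cobordism. Let $V_r:Y_r\to Y$ be the same manifold with the opposite orientation; we identify their spin$^c$ structures.

Capping off the core disk gives a class $\hat K\in H_2(W_r;\Q)$. We orient the disk and the class so that the dual of the disk restricts to $\PD[K]$ on $Y$ and evaluates to $r$ on $\hat K$. A spin$^c$ structure on $W_r$ is determined by a pair $\xi=(\s,A)$, where $\s$ is its restriction to $Y$ and
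\[
\langle c_1,\hat K\rangle=2A-r.
\]
The set $\Xi$ of pairs that occur is independent of $r$, as the proof of Lemma \ref{blow} shows. We put
\[
\tau\xi=(\s,A+1),\qquad \xi+\lambda_r=(\s+\PD[K],A+r).
\]
The pairs over a given $\s$ form one orbit of $\tau$. The second operation adds the dual of the core disk, and two pairs agree on $Y_r$ exactly when they differ by a multiple of $\lambda_r$. We write $E(Y,\xi)$ and $E(Y_r,\xi)$ for the groups of the restrictions, and
\[
f_{r,\xi}=E(W_r,\xi),\qquad h_{l,\xi}=E(V_l,\xi).
\]
For non-zero framings, (P2) gives
\begin{equation}\label{deg}
\deg f_{r,\xi+\lambda_r}-\deg f_{r,\xi}=2A=\deg h_{l,\xi}-\deg h_{l,\xi+\lambda_l}.
\end{equation}

Let $\BB=\bigoplus_{\xi\in\Xi}E(Y,\xi)$. We call $\xi$ the \textit{position} of a summand, and let $\tau$ act by shifting positions. The maps above assemble into $f_r:\BB\to E(Y_r)$ and $h_l:E(Y_l)\to\BB$. Let $M_r:Y_r\to Y_{r+1}$ be the two-handle attached along a $(-1)$-framed meridian, and let $g_r$ be the sum of its maps.

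\begin{lemma}\label{blow}
With $\theta=\sum_{j\in\Z}U^{j(j-1)/2}\tau^j$ we have
\[
g_rf_r=f_{r+1}\theta,\qquad h_{l+1}g_l=\theta h_l.
\]
For $l>0$, the image of $h_{l,\xi}$ lies in the images of $h_{l+1,\xi}$ and of $h_{l+1,\tau\xi}$, and the image of $(h_{l,\xi},h_{l,\xi+\lambda_l})$ lies in that of $(h_{l+1,\xi},h_{l+1,\xi+\lambda_{l+1}})$.
\end{lemma}
\begin{proof}
The composite $M_r\circ W_r$ is the blow-up of $W_{r+1}$, and $V_{l+1}\circ M_l$ is the blow-up of $V_l$. In both cases, the class $\hat K$ for the larger framing is the class $\hat K$ for the smaller one plus the exceptional class $e$. So a spin$^c$ structure which is $\xi$ for the smaller framing and has $c_1(e)=2j-1$ is $\tau^j\xi$ for the larger one. The identities follow from (P1) and (P3).

For $l>0$ the composition law has a single term, and the cases $j=0,1$ give the first two inclusions. Adding the dual of the core disk of $V_{l+1}$ does not change the restriction to $M_l$, and takes $(\xi,j=0)$ to $(\xi+\lambda_l,j=1)$. This gives the last inclusion.
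\end{proof}

\begin{defn}
The \textit{relation} associated to $(K,\xi)$ is the submodule
\[
R^E_\xi=R^E_\xi(K)\subset E(Y,\s)\oplus E(Y,\s+\PD[K])
\]
given by the increasing union, over $l>0$, of the images of $(h_{l,\xi},h_{l,\xi+\lambda_l})$.
\end{defn}

The relation depends only on $\xi$ and the isotopy class of $K$, and it pairs degree $d$ with degree $d-2A$. Reversing $K$ exchanges the two summands.

\begin{lemma}\label{square}
Let $(X,\ft):Y\to Y'$ be elementary. Let $K\subset Y$ be disjoint from the attaching circle, let $K'\subset Y'$ be the same knot, and set $\ft^+=\ft+\PD[K\times I]$. For $\xi=(\ft|_Y,A)$ put $\xi'=(\ft|_{Y'},A+\delta)$, where $2\delta=\deg E(X,\ft)-\deg E(X,\ft^+)$.

Let $r,r'\neq0$ be the labels of one framing in $Y$ and in $Y'$, so that $r'-r$ is independent of the framing, and let $X_r:Y_r\to Y'_{r'}$ be given by the handle of $X$. There are spin$^c$ structures $\fu,\mathfrak v$ on $X_r$ such that in both theories
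\[
f_{r',\xi'}\,E(X,\ft)=E(X_r,\fu)\,f_{r,\xi},\qquad E(X,\ft)\,h_{r,\xi}=h_{r',\xi'}\,E(X_r,\mathfrak v).
\]
These identities also hold, with the same $\fu$ and $\mathfrak v$, after replacing $(\ft,\xi,\xi')$ by $(\ft^+,\xi+\lambda_r,\xi'+\lambda_{r'})$. In particular $E(X,\ft)\oplus E(X,\ft^+)$ maps $R^E_\xi(K)$ into $R^E_{\xi'}(K')$.
\end{lemma}
\begin{proof}
Each identity comes from attaching two disjoint handles in the two possible orders, which gives it for some $\xi'$. The replacement adds to the spin$^c$ structure the dual of a disk which contains $K\times I$ and is disjoint from $X_r$. Comparing the degrees of the two versions by \eqref{deg} identifies $\xi'$.
\end{proof}

Finally we quote the surgery formulas in Heegaard Floer homology.

\begin{teor}[\cite{OSrat}, Theorems 4.1 and 6.1]\label{OS}
There are graded modules $\cA_\xi$, homogeneous maps $v_\xi:\cA_\xi\to F(Y,\s)$ and $v'_\xi:\cA_\xi\to F(Y,\s+\PD[K])$, and a constant $A_0>0$, such that the following hold.
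\begin{enumerate}
\item For $l\geq2A_0$ and $|A|\leq l/2$ there is an isomorphism $F(Y_l,\xi)\cong\cA_\xi$ which identifies $h_{l,\xi}$ with $v_\xi$ and $h_{l,\xi+\lambda_l}$ with $v'_\xi$.
\item The map $v_\xi$ is an isomorphism for $A\geq A_0$, and $v'_\xi$ is an isomorphism for $A\leq-A_0$.
\item For $r\neq0$, let $D:\bigoplus\cA_\xi\to\BB$ have components $v_\xi$ and $v'_\xi$ in positions $\xi$ and $\xi+\lambda_r$. Then $D$ and $f_r$ are consecutive maps in an exact triangle, which splits according to the spin$^c$ structures on $Y_r$.
\end{enumerate}
\end{teor}

\chapter{The analysis of a two-handle}

In this chapter we recover part of Theorem \ref{OS} for monopole Floer homology, and deduce a first comparison between maps in the two theories. The knot $K\subset Y$ is fixed, and we often omit $E$ from the notation for relations.

\section{A periodic exact sequence}

We need a case of the relation for embedded spheres which goes back to Fintushel and Stern (\cite{FS}).

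\begin{lemma}\label{sphere}
Suppose a cobordism $X:Y_-\to Y_+$ contains a sphere $S$ of square $-n<0$, and $\langle c_1(\ft),S\rangle=mn$ with $m$ odd. Then $E(X,\ft)=E(X,\ft+m\PD[S])$.
\end{lemma}
\begin{proof}
Let $X_1:Y_-\to Y_-\#L$ be the boundary sum of a collar of $Y_-$ and a neighborhood of $S$; here $L$ is a lens space. The two spin$^c$ structures agree outside $X_1$. As $H^1(X_1)$ surjects onto $H^1(Y_-\#L)$, the composition law along $Y_-\#L$ has a single term. So it suffices to treat $X_1$. Let $\ft_m$ be the spin$^c$ structure on $X_1$ with the given restriction to $Y_-$ and $c_1(S)=mn$. We must show that $\ft_m$ and $\ft_{-m}$ induce the same map.

Embed $X_1$ in $(I\times Y_-)\#n\CPb$ with $[S]=e_1+\dots+e_n$, and let $X_2:Y_-\#L\to Y_-$ be the complement. Extend $\ft_m$ by requiring $c_1(e_i)=m$ for all $i$. These extensions differ by multiples of $\PD[S]$, so they have a common restriction $\fu$ to $X_2$. By (P3),
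\[
E(X_2,\fu)\,E(X_1,\ft_m)=U^{n(m^2-1)/8}.
\]
The case $m=1$ shows that $E(X_2,\fu)$ is a split surjection. Its source and target are isomorphic, by the connected sum formula of \cite{OSprop} and (P6). So it is injective by (P7), and the claim follows.
\end{proof}

Let $n=l-r>0$. The two core disks in $W_r\circ V_l$ form a sphere of square $-n$. Its dual adds $\lambda_l$ on $V_l$ and $\lambda_r$ on $W_r$. The spin$^c$ structure given by $\xi$ on $V_l$ and $\tau^{jn}\xi$ on $W_r$ evaluates to $(2j+1)n$ on this sphere. Hence
\begin{equation}\label{reflect}
f_{r,\tau^{jn}\xi}\,h_{l,\xi}=f_{r,\tau^{-(j+1)n}\eta}\,h_{l,\eta},\qquad \eta=\xi+(2j+1)\lambda_l.
\end{equation}
Define $f_r^{(n)}:\BB\to E(Y_r)$ by $f^{(n)}_r(b)=\sum_jf_r(\tau^{jn}b)$. The sum is finite by (P1), and the map vanishes on $(1+\tau^n)\BB$. Equation \eqref{reflect} cancels the terms of $f_r^{(n)}h_{r+n}$ in pairs, so
\begin{equation}\label{zero}
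f_r^{(n)}h_{r+n}=0.
\end{equation}

\begin{lemma}\label{periodic}
If $n$ is a power of two, then $\ker f_r^{(n)}=\operatorname{im}h_{r+n}+(1+\tau^n)\BB$ for every $r$.
\end{lemma}
\begin{proof}
For $n=1$ we have $\BB/(1+\tau)\BB=E(Y)$, and this is (P5). Assume the statement for $n$. As we work in characteristic two,
\[
\theta^n=\sum_jU^{nj(j-1)/2}\tau^{nj}\equiv u\,(1+\tau^n)\pmod{1+\tau^{2n}},
\]
where $u=\sum_{j\geq1}U^{nj(j-1)/2}$ is invertible. Note also that $f_r^{(2n)}(1+\tau^n)=f_r^{(n)}$.

Suppose $f_r^{(2n)}b=0$. Applying $g_{r+n-1}\cdots g_r$ and using Lemma \ref{blow}, we get $f^{(n)}_{r+n}b=0$. So $b=h_{r+2n}x+(1+\tau^n)b'$. By \eqref{zero} we then have $f_r^{(n)}b'=0$, so $b'=h_{r+n}x'+(1+\tau^n)b''$. Modulo $1+\tau^{2n}$ we obtain
\[
b\equiv h_{r+2n}x+u^{-1}\theta^nh_{r+n}x',
\]
which is in the image of $h_{r+2n}$ by Lemma \ref{blow}.
\end{proof}

\section{The kernel of a two-handle map}

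\begin{lemma}\label{deeph}
After enlarging $A_0$, the map $h_{l,\xi}$ is an isomorphism in both theories whenever $A_0\leq A\leq l-A_0$.
\end{lemma}
\begin{proof}
For $F$ this follows from Theorem \ref{OS}. By (P2) and (P6), it is enough to prove surjectivity for $G$.

Given $b\in G(Y,\s)$, fix $r$ and place $b$ in a position where $f_r$ kills it. For $n$ a large power of two we have $f_r^{(n)}b=0$. By Lemma \ref{periodic}, $b$ lies in the sum of the images of the maps $h_{r+n,\xi}$ with $\xi$ over $\s$.

For $l>0$, the image of $h_{l,\xi}$ increases with both $A$ and $l-A$, by Lemma \ref{blow}. It contains the tower, which has finite codimension. So it is everything once $A$ and $l-A$ are large.
\end{proof}

It follows that $R_\xi$ is the graph of a map defined on the first summand if $A\geq A_0$, and of a map defined on the second summand if $A\leq-A_0$.

Consider a homogeneous element of $E(Y_l,\xi)$, with $l\geq 2A_0$ and $|A|\leq l/2$. Its \textit{leading term} is its image under $h_{l,\xi}$ if $A\geq0$, and under $h_{l,\xi+\lambda_l}$ if $A<0$. Its \textit{height} is the degree in which the leading term lies. By Theorem \ref{OS} and (P6), the modules $E(Y_l,\xi)$, graded by height, fall into finitely many isomorphism classes. By (P4) there is therefore a constant $H$, independent of $l$ and $\xi$, such that a non-zero element of height greater than $H$ lies in the tower and has non-zero leading term.

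In particular, the union defining $R_\xi$ is attained for large $l$. In each degree, the dimension of $R_\xi$ is at most that of $\cA_\xi$.

\begin{prop}\label{kernel}
Let $r\neq0$, and regard $R_\xi$ as a submodule of $\BB$ supported in positions $\xi$ and $\xi+\lambda_r$. In both theories
\[
\ker f_r=\sum_{\xi\in\Xi}R_\xi.
\]
\end{prop}
\begin{proof}
Call the right hand side $R$. The case $j=0$ of \eqref{reflect} shows that $R\subset\ker f_r$.

Let $f_rb=0$, and enlarge $H$ so that it bounds the degrees occurring in $b$. Take $n$ a large power of two and $l=r+n$. Then $f_r^{(n)}b=0$, so $b\equiv h_lx$ modulo $1+\tau^n$ for some $x$.

Split $x$ into homogeneous pieces, each lying in some $E(Y_l,\xi)$ with $-l/2\leq A<l/2$. A piece contributes terms in the positions $\xi+i\lambda_l$, which agree with $\xi+i\lambda_r$ modulo $\tau^n$. Call the terms with $i=0,1$ the \textit{main} terms. By \eqref{deg}, the main term which is not leading has degree less than the height, unless $A=0$. All other terms have degree at most the height minus $l$. So for large $l$, a piece of height at most $H$ contributes only main terms. Let $b_0\in R$ be the sum of all main terms, placed in the positions $\xi$ and $\xi+\lambda_r$.

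Suppose $r<0$. Then $b$ and $b_0$ are supported where $r-l/2\leq A<l/2$, an interval of length $n$. Leading terms coming from different $\xi$ have different positions in this interval. None of these has $A=r$, which is where the second main term of a piece with $A=0$ lies. So the leading term of a piece of maximal height is not cancelled, and all heights are at most $H$. Hence $b\equiv b_0$ modulo $1+\tau^n$, and the bound on the supports gives $b=b_0$.

Suppose $r>0$. Modulo $R$, an element in a position $\xi$ with $A\geq A_0$ can be moved to $\xi+\lambda_r$, and this lowers its degree by $2A$. After finitely many moves it vanishes, so it lies in $R$. Moving in the other direction gives the same conclusion for $A\leq-A_0$. By (P4), a tower element in any position can be moved to a tower element in the next position. So all tower elements lie in $R$.

The terms of $h_lx$ which are not main are tower elements. Thus $b+b_0+t\in(1+\tau^n)\BB$ for some sum $t$ of tower elements. We may take all three summands supported in $-l/2\leq A<l/2+r$, an interval of length $n+2r$. Then $b+b_0+t$ is supported within $2r$ of the ends of this interval, so it lies in $R$. Hence $b\in R$.
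\end{proof}

\begin{cor}\label{window}
Let $r<0$. The following hold in both theories.
\begin{enumerate}
\item If $I\geq0$ and $(I+1)|r|\geq|A|+A_0$, then the kernel of $f_r$ on the positions $\xi+i\lambda_r$ with $-I\leq i\leq I+1$ is $\sum_{|i|\leq I}R_{\xi+i\lambda_r}$.
\item If $|r|\geq|A|+A_0$, then $R_\xi=\ker(f_{r,\xi}+f_{r,\xi+\lambda_r})$.
\item If $r+A_0\leq A\leq-A_0$, then $f_{r,\xi}$ is an isomorphism.
\end{enumerate}
\end{cor}
\begin{proof}
Write an element of the kernel in (1) as a finite sum of elements $y_i\in R_{\xi+i\lambda_r}$. For $i<-I$ this relation is a graph over its first summand, so the non-zero $y_i$ with the least such $i$ would leave an uncancelled term. The case $i>I$ is symmetric. This proves (1), and (2) is the case $I=0$.

In the situation of (3), $R_\xi$ is a graph over its second summand, so $f_{r,\xi}$ is injective by (2). Parts (2) and (3) of Theorem \ref{OS} show that $F(Y_r,\xi)\cong F(Y,\xi)$. Now apply (P6) and (P7).
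\end{proof}

Thus $(V_r,\xi)$ for $r>0$, and $(W_r,\xi)$ for $r<0$, is an equivalence whenever $A$ lies between $0$ and $r$ at distance at least $A_0$ from both. We then say that $(r,\xi)$ is \textit{deep}.

\section{Transfer of isomorphisms}

\begin{lemma}\label{onto}
Let $r<0$. If the image of $f_r$ contains $F(Y_r,\xi)$ in the theory $F$, then it contains $G(Y_r,\xi)$ in the theory $G$.
\end{lemma}
\begin{proof}
Grade $\BB$, and with it the modules $\cA_\xi$, so that $f_r$ and $D$ have degree zero. Fix a degree $d$. By hypothesis, $D$ is injective on the summands indexed by the $\xi+i\lambda_r$. So in the theory $F$ the sum in Corollary \ref{window}(1) is direct, and its terms are copies of the $\cA_{\xi+i\lambda_r}$. For large $I$ this gives
\[
\dim F_d(Y_r,\xi)=\sum_{i=-I}^{I+1}\dim F_d(Y,\xi+i\lambda_r)-\sum_{i=-I}^{I}\dim(\cA_{\xi+i\lambda_r})_d.
\]
By the same corollary and (P6), the right hand side is a lower bound for the dimension of the image of $f_r$ in $G_d(Y_r,\xi)$. The left hand side is $\dim G_d(Y_r,\xi)$.
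\end{proof}

\begin{prop}\label{transfer}
Suppose $v_{\tau^j\xi}$ is an isomorphism for all $j\geq0$. Then $h_{l,\xi}$ is an isomorphism in the theory $G$ for all large $l$. In particular $R^G_\xi$ is the graph of a map defined on $G(Y,\s)$.
\end{prop}
\begin{proof}
Let $J_\eta\subset G(Y,\s)$ be the image of $h_{l,\eta}$ for large $l$, so that $J_\eta\subset J_{\tau\eta}$. By (P6) it suffices to show that $J_\xi$ is everything. This holds for $J_{\tau^j\xi}$ with $j$ large, and we argue by downward induction. Suppose it holds for $\eta=\tau^j\xi$, where $j\geq1$.

Regard $K$ as the connected sum of itself with the closure of the two-strand braid $\sigma^{-1}$, and give the braid axis the framing $-1$. Blowing down the axis replaces $\sigma^{-1}$ by $\sigma$. This does not change the knot, and it raises the framing by four. So the axis defines a negative definite two-handle cobordism $X:Y_l\to Y_{l+4}$.

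The composite $V_{l+4}\circ X$ is the blow-up of $V_l$, and the two classes $\hat K$ differ by twice the exceptional class $e$. The spin$^c$ structures $\fu_m$ on $X$ which can be glued to $(V_{l+4},\eta)$ are indexed by the odd integer $m=c_1(e)$. In both theories
\begin{equation}\label{axis}
h_{l+4,\eta}\,E(X,\fu_m)=U^{(m^2-1)/8}\,h_{l,\tau^{-2-m}\eta}.
\end{equation}
Take $l$ large. The case $m=-1$ and the hypothesis show that $F(X,\fu_{-1})$ is an isomorphism. By Lemma \ref{onto}, applied to the axis, the images of the maps $G(X,\fu_m)$ span $G(Y_{l+4},\eta)$. Now \eqref{axis} gives
\[
G(Y,\s)=J_\eta\subset J_{\tau^{-1}\eta}+J_{\tau^{-3}\eta}+U\,G(Y,\s)=J_{\tau^{-1}\eta}+U\,G(Y,\s).
\]
So $U$ is surjective on $G(Y,\s)/J_{\tau^{-1}\eta}$. This quotient is finite dimensional and $U$ is nilpotent on it, so it vanishes.
\end{proof}

\chapter{Monopole Floer homology for marked diagrams}

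In this chapter we attach monopole Floer groups to subcomplexes of a Heegaard Floer complex, and compute the maps between them.

\section{Marked diagrams}

Fix a Heegaard diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ of a rational homology sphere $Y$, and a generator $\mathbf x_0$. A \textit{cell} is a pair $e=(\mathbf x,\phi)$, where $\mathbf x$ is a generator and $\phi$ is a domain from $\mathbf x_0$ to $\mathbf x$. Its degree is minus the Maslov index of $\phi$, and $n_z(e)$ is the multiplicity of $\phi$ at $z$.

The cells form a basis of the complex $C=\mathit{CF}^\infty$. The differential adds the domains of holomorphic disks, and $U$ adds $[\Sigma]$. There are finitely many cells up to the action of $U$. We write $e\leq\tilde e$ if $n_z(e)\leq n_z(\tilde e)$ for all $z$. A set of cells which is closed upwards for this partial order spans a subcomplex.

A \textit{level} is a pair $a=(z,k)$, where $z$ is a point off the curves and $k\in\Z$. Put $\nu_a=n_z-k$, and let $C_a$ be the span of the cells with $\nu_a\geq0$. Up to a shift in degree, $C/C_a$ is the complex $\mathit{CF}^+(Y,\s_a)$ with basepoint $z$, where $\s_a=\s_z(\mathbf x_0)$. We let $E(a)$ be $E(Y,\s_a)$ with this shift, so that $F(a)=H_*(C/C_a)$. A \textit{marked diagram} is a diagram with a choice of $\mathbf x_0$ and a finite set of levels.

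Let $a,b$ be levels. We may assume that their points are distinct, by moving one slightly. The two points determine a knot $K_{ab}$, formed by an arc avoiding $\boldsymbol\alpha$ and an arc avoiding $\boldsymbol\beta$, pushed into the respective handlebodies. We use the orientation convention for which $\s_b=\s_a+\PD[K_{ab}]$. Let $\xi_{ab}=(\s_a,A)$, where $2A$ is the difference between the absolute degrees of a cell for $a$ and for $b$. The proof of Proposition \ref{surgery} shows that this pair lies in $\Xi$. We obtain a graded submodule
\[
R^E(a,b)=R^E_{\xi_{ab}}(K_{ab})\subset E(a)\oplus E(b),
\]
and $R^E(b,a)$ is its transpose. Replacing $C_b$ by $U^{-1}C_b$ replaces $\xi_{ab}$ by $\tau\xi_{ab}$.

Heegaard moves supported away from the marked points do not change the groups $E(a)$, the knots or the relations. They induce chain homotopy equivalences of $C$. As in the invariance of the knot filtration (\cite{OSknot}), these maps and their homotopies preserve every $C_a$, because multiplicities at the marked points are non-negative. So the moves preserve the homology of each subquotient formed from the $U^jC_a$ by sums and intersections.

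\begin{lemma}\label{moves}
Let $a$ be a level. By moves supported away from the marked points we can arrange either of the following.
\begin{enumerate}
\item For a given oriented knot $K$ and a given $\xi$ over $\s_a$, there is a new level $b$ with $(K_{ab},\xi_{ab})=(K,\xi)$.
\item The diagram is nice for $a$, that is, every region not containing the point of $a$ is a bigon or a square.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), project $K$ to $\Sigma$ and stabilize at the crossings. Then $K$ is a simple closed curve on $\Sigma$, and we may assume that it passes through the point $z$ of $a$ and no other marked point. Put a new point on $K$ close to $z$. A finger move of the $\alpha$-curves along the long arc between the two points moves all their intersections with $K$ to the short arc. The two points now represent $K$. We obtain either orientation by choosing the side of $z$ on which the new point lies, and every $\xi$ by choosing the integer of the level.

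For (2), apply the algorithm of Section 4 of \cite{SW}. It consists of finger moves and handleslides supported near arcs and curves, and these can be chosen to miss a finite set.
\end{proof}

\section{Sums and intersections}

The next result is the large surgery theorem, with all the marked points kept in the diagram. We write $O(1)$ for a quantity bounded independently of $p$ and $q$.

\begin{prop}\label{surgery}
Let $a,b$ be levels, and put $K=K_{ab}$ and $\xi=\xi_{ab}$. For either sign and all sufficiently large $p,q$, there is a marked diagram of $Y_r$, where $r=\pm(p+q)+O(1)$. It has a level $c'$ for each old level $c$, and one further level $m$. With $X=V_r$ if $r>0$ and $X=W_r$ if $r<0$, the following hold.
\begin{enumerate}
\item There is a bijection of cells $e\mapsto e'$, preserving degrees, such that $\nu_{c'}(e')=\nu_c(e)$. Moreover $\nu_m(e')$ is the minimum of $\nu_a(e)$ and $\nu_b(e)$ if $r>0$, and their maximum if $r<0$. There is a chain homotopy equivalence between $C$ and $C'$ which respects all the subcomplexes $C_c$ and $C'_{c'}$.
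\item Each old level $c$ determines a spin$^c$ structure $\ft_c$ on $X$, for which $A=\pm p+O(1)$. Call the triples
\[
(c,c',\ft_c),\qquad(a,m,\xi),\qquad(b,m,\xi+\lambda_r)
\]
the \textit{strands}. The spin$^c$ structure of a strand induces a map of degree zero between the groups of its two levels. In the theory $F$ this is the map induced by the equivalence in (1).
\item In both theories, the maps of any two strands send the relation between their sources into the relation between their targets.
\end{enumerate}
\end{prop}
\begin{proof}
We follow Section 4 of \cite{OSknot} and of \cite{OSrat}. Let $u,v$ be the points of $a,b$.

Attach a tube to $\Sigma$ with feet next to $u$ and $v$. Let $\beta_0$ be its belt circle. Let $\alpha_0$ run over the tube and return along an arc avoiding the other $\alpha$-curves. This is a stabilization followed by handleslides over $\beta_0$, all away from the marked points. The curve $\beta_0$ is a meridian of $K$, and it meets the $\alpha$-curves in one point. So the cells and their multiplicities at the marked points are unchanged.

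Let $\gamma_0$ run over the tube and return along a fixed arc avoiding the $\beta$-curves. In the tube we let it wind $p$ times on the side of $u$, cross $\beta_0$ once, and wind $q$ more times. Let the other curves of $\boldsymbol\gamma$ be small translates of the other $\beta$-curves. Then $(\Sigma,\boldsymbol\alpha,\boldsymbol\gamma)$ represents $Y_r$, with the sign of $r$ given by the direction of the winding. The triple $(\boldsymbol\alpha,\boldsymbol\beta,\boldsymbol\gamma)$ for $r<0$, or $(\boldsymbol\alpha,\boldsymbol\gamma,\boldsymbol\beta)$ for $r>0$, represents $X$.

Choose points $m_u,m_v$ next to $\beta_0\cap\gamma_0$, on the same side of $\gamma_0$ and on opposite sides of $\beta_0$. In the old diagram they lie in the regions of $u$ and $v$. In the new diagram they lie in one region, and we place $m$ there.

For each old generator and each integer $k$ with $|k|<\min(p,q)$, there is a unique small triangle $\psi$ joining it to a generator in the winding region with
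\[
n_{m_u}(\psi)-n_{m_v}(\psi)=k,\qquad\min\big(n_{m_u}(\psi),n_{m_v}(\psi)\big)=0.
\]
It is supported in the tube and in the thin strips between parallel curves. It has index zero and one holomorphic representative. Given a cell $e$, choose the small triangle $\psi_e$ at its generator for which
\[
\nu_a(e)\mp n_{m_u}(\psi_e)=\nu_b(e)\mp n_{m_v}(\psi_e),
\]
with the upper sign for $r>0$. The common value is the minimum or maximum in (1). Only finitely many $k$ are needed, since $\nu_a-\nu_b$ is invariant under $U$.

Combine the domain between two cells with their two small triangles. By the displayed condition, the boundary of the result contains no multiple of $\beta_0$. After a correction in the thin strips it is therefore a domain in the new diagram. This defines $e\mapsto e'$, and shows that the $\psi_e$ lie in one spin$^c$ class.

To see that $e\mapsto e'$ is onto, use the homomorphism $H_1(Y_r)\to\Q/r\Z$ given by linking with $K$. One turn along the winding region changes the class of a generator by the meridian, which maps to $1$. The generators outside the winding region are at bounded distance from those at its ends. So for large $p$ and $q$ the class contains no further generators.

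The count of triangles in this spin$^c$ class is a chain map $\Gamma$. Identify $e$ with $e'$. A triangle from $e$ to $\tilde e$ has multiplicity $n_z(\tilde e)-n_z(e)$ at each $z$ outside the tube and the strips, and every old region contains such a point. So if the triangle is positive then $\tilde e\geq e$. If $\tilde e=e$, it differs from $\psi_e$ by a periodic domain in the strips, and positivity forces it to be $\psi_e$. Thus $\Gamma(e)$ is $e$ plus strictly larger cells of the same degree. Hence $\Gamma$ is an isomorphism, and it and its inverse respect all the $C_c$. This proves (1).

Each point $z$ off the three sets of curves turns the class of the $\psi_e$ into a spin$^c$ structure $\ft_z$ on $X$. With $z$ as basepoint, $\Gamma$ computes $F(X,\ft_z)$. Two such points $z,z'$ can be joined by an arc avoiding $\boldsymbol\alpha$, and by an arc avoiding both $\boldsymbol\beta$ and $\boldsymbol\gamma$. So they determine a knot $K_{zz'}$ in the exterior of $K$, which is the knot they represent in both diagrams. We have
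\begin{equation}\label{change}
\ft_{z'}=\ft_z+\PD[K_{zz'}\times I],
\end{equation}
see Section 3 of \cite{Zem2}.

For $m_u,m_v$ this knot is the framing curve, so $\ft_{m_v}=\ft_{m_u}+\lambda_r$. As $\Gamma$ preserves degrees, \eqref{deg} gives $\ft_{m_u}=\xi$. When $z$ crosses $\gamma_0$, the knot in \eqref{change} is a meridian, and $A$ changes by one. For two old marked points the knot can be chosen outside the tube, independently of $p$ and $q$. Going from $m_u$ to $u$, then to $v$ outside the tube, and then to $m_v$, the value of $A$ changes by $r$ in total. So the three changes are $\pm p$, $0$ and $\pm q$, up to $O(1)$. This proves (2). Part (3) follows from \eqref{change} and Lemma \ref{square}.
\end{proof}

We call this operation the \textit{positive} or \textit{negative surgery} on $(a,b)$. It produces a level whose subcomplex is $C_a\cap C_b$ or $C_a+C_b$, respectively. It also shows that $R^F(a,b)$ is the image of $H_*(C/(C_a\cap C_b))$, and that $v_{\tau^j\xi}$ is the projection
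\begin{equation}\label{vmap}
H_*\big(C/(C_a\cap U^{-j}C_b)\big)\rightarrow H_*(C/C_a).
\end{equation}

\begin{lemma}\label{preserve}
For large $p,q$, the cobordisms $(X,\ft_c)$ are equivalences, and they identify $R^E(c_1,c_2)$ with $R^E(c_1',c_2')$ for all old levels $c_1,c_2$.
\end{lemma}
\begin{proof}
The pairs $(r,\ft_c)$ are deep, so we have equivalences. One inclusion between the relations is part (3) above. For the other, let $L=K_{c_1c_2}$, and recall that the link $K\cup L$ does not depend on $p,q$.

If $r>0$, fix a framing $l$ for which $R^E(c_1,c_2)$ is the image of the group of $Y_l(L)$. Apply Lemma \ref{square} to the handle $V_l(L)$ and the knot $K$. For large $p,q$, the resulting handle along $K\subset Y_l(L)$ is deep as well, hence an equivalence. By the two commutative squares of that lemma, applied now to $X$ and $L$, every element of $R^E(c_1,c_2)$ comes from $R^E(c_1',c_2')$.

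If $r<0$, fix instead a negative framing of $L$ for which $R^E(c_1,c_2)$ is the kernel in Corollary \ref{window}(2). The same argument identifies this kernel with the corresponding kernel for $L\subset Y_r$. The latter contains $R^E(c_1',c_2')$ by Proposition \ref{kernel}.
\end{proof}

A \textit{refinement} of a marked diagram is a finite sequence of Heegaard moves away from the marked points, additions of levels, and surgeries. At each surgery $p$ and $q$ may be taken as large as we like. A refinement preserves the groups and relations of the old levels, and the homology of the subquotients they define. We therefore drop the primes.

\section{A functor on subcomplexes}

\begin{prop}\label{functor}
The following hold in both theories.
\begin{enumerate}
\item If $C_a\subset C_b$, then $R^E(a,b)$ is the graph of a module map $\rho_{ab}:E(a)\to E(b)$ of degree zero, which maps the tower onto the tower. In the theory $F$ it is induced by the projection.
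\item We have $\rho_{aa}=1$, and $\rho_{bc}\rho_{ab}=\rho_{ac}$ if $C_a\subset C_b\subset C_c$.
\item If $C_m=C_a\cap C_b$, then $R^E(a,b)$ is the image of $(\rho_{ma},\rho_{mb})$. If $C_n=C_a+C_b$, then it is the kernel of $\rho_{an}+\rho_{bn}$.
\item If $UC_b\subset C_a\subset C_b$ and $C_b/C_a$ is acyclic, then $\rho_{ab}$ is an isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
In case (1) the maps \eqref{vmap} are the identity for $j\geq0$, so Proposition \ref{transfer} applies. The claim about towers is (P4). In case (4) the same proposition also applies to the pair $(b,a)$, because $C_b\cap U^{-j}C_a$ is $C_a$ for $j=0$ and $C_b$ for $j\geq1$. So the relation is a graph in both directions.

For (2), perform the positive surgery on $(a,b)$. Apply Proposition \ref{surgery}(3) to the strand of $c$ paired with each of the two strands of $m$. This gives
\begin{equation}\label{theta}
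\rho_{ac}\,h_{r,\xi}=\rho_{mc},\qquad\rho_{bc}\,h_{r,\xi+\lambda_r}=\rho_{mc}.
\end{equation}
As $h_{r,\xi+\lambda_r}=\rho_{ab}h_{r,\xi}$ and $h_{r,\xi}$ is onto, the composition law follows. Then $\rho_{aa}$ is idempotent, and it is invertible by (4), so it is the identity.

For (3), note that by (2) any two levels with the same subcomplex are identified, compatibly with all the maps $\rho$. So we may take $m$ to be the level produced by the positive surgery on $(a,b)$. The first identity in \eqref{theta} needs only $C_a\subset C_c$, and taking $c=a$ gives $\rho_{ma}=h_{r,\xi}$. Similarly $\rho_{mb}=h_{r,\xi+\lambda_r}$, and this proves the first claim. For the negative surgery we find in the same way $\rho_{an}=f_{r,\xi}$ and $\rho_{bn}=f_{r,\xi+\lambda_r}$, and we apply Corollary \ref{window}(2).
\end{proof}

We say that a subcomplex $B$ is \textit{realized} if $B=C_a$ for some level $a$, and then write $E(B)=E(a)$. Thus $E$ is a functor on realized subcomplexes, and $F(B)=H_*(C/B)$. Sums and intersections can be realized by surgeries, without changing the cells. By part (3), the \textit{Mayer-Vietoris sequence}
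\[
E(B\cap B')\rightarrow E(B)\oplus E(B')\rightarrow E(B+B')
\]
is exact. We record three consequences, in a fixed degree $d$.
\begin{itemize}
\item[(M1)] If $E_d(B\cap B')\to E_d(B')$ is injective, so is $E_d(B)\to E_d(B+B')$.
\item[(M2)] If $E_d(B+B')=0$, then $E_d(B\cap B')\to E_d(B)$ is onto.
\item[(M3)] If $B\subset B'$ and $H_{d-1}(B)=H_d(B')=0$, then $E_d(B)\to E_d(B')$ is injective.
\end{itemize}
The first two follow from exactness. For the third, recall that the tower of $F(B)$ is the image of $H_*(C)$. The hypotheses say that $F_d(B)$ lies in the tower, and that the tower of $F(B')$ has the full dimension of $H_d(C)$ in degree $d$. By (P6) the same holds for $G$. The claim follows because towers map onto towers.

\section{The computation of the functor}

\begin{teor}\label{lattice}
Fix a marked diagram and a degree $d$.
\begin{enumerate}
\item There are isomorphisms $\psi_a:F_d(a)\to G_d(a)$, one for each level, which carry $R^F(a,b)$ onto $R^G(a,b)$ in degree $d$ for all $a,b$.
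\item After a refinement, for each original level $a$, the hyperplanes of $F_d(a)$ of the form $\ker\rho_{ab}$ have zero intersection.
\end{enumerate}
\end{teor}

We first show how to realize enough subcomplexes.

\begin{lemma}\label{realize}
Suppose the diagram is nice for a level $t$. Then every subcomplex $B$ spanned by cells with $UC_t\subset B\subset C_t$ can be realized by adding levels and performing surgeries.
\end{lemma}
\begin{proof}
Let $e<\tilde e$ be cells with $\nu_t=0$. Their difference is a non-zero positive domain made of bigons and squares, and it is not periodic. Its Euler measure is non-negative and its point measures are positive, so it has index at least one. If the index is one, it is an empty embedded bigon or square, and it contributes to the differential. See Section 3 of \cite{SW} and Section 6 of \cite{OSS}.

It follows that $B$ is closed upwards if, for some $k$, it contains all cells of $C_t$ of degree at most $k-2$ and no cell with $\nu_t=0$ of degree greater than $k$. In that case $B$ is the sum of $UC_t$ and finitely many subcomplexes spanned by sets $\{\tilde e\geq e\}$. Each of these is an intersection of subcomplexes $C_c$, one for each region. So $B$ can be realized.

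In general, let $B_k$ be spanned by $UC_t$, the cells of $C_t$ of degree at most $k-2$, and the cells of $B$ of degree at most $k$. It is closed upwards by the previous paragraph. A positive domain of index greater than one made of bigons and squares is a sum of positive domains of index one, so $B$ itself is closed upwards, and the same argument applies. We will use only the subcomplexes of the form $B_k$, for which this last step is not needed.
\end{proof}

Let $\cB$ be the family of all subcomplexes $U^j(C_a\cap C_b)$, where $j\in\Z$ and $a,b$ are original levels, possibly equal. Cells of bounded degree need not be closed upwards in an arbitrary diagram. The next lemma provides substitutes for the $d$-skeleton and the $(d-2)$-skeleton of $C$.

\begin{lemma}\label{skeleton}
After a refinement there are subcomplexes $S\subset T$ spanned by cells, with $UT\subset S$, such that the following hold.
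\begin{enumerate}
\item $H_j(B/(B\cap T))=0$ for $j\leq d$ and $B\in\cB\cup\{C\}$.
\item $H_j(S/(B\cap S))=0$ for $j\geq d-1$ and $B\in\cB\cup\{0\}$.
\item The cells of $T/S$ have degree $d$ or $d-1$, and every subcomplex spanned by cells between $S$ and $T$ is realized.
\end{enumerate}
\end{lemma}
\begin{proof}
Say that a subcomplex $P$ has \textit{dimension at most $k$} if $H_j(P/(B\cap P))=0$ for all $j>k$ and $B\in\cB\cup\{0\}$. This condition and condition (1) are preserved by refinement. As $\cB$ is invariant under $U$, if $P$ has dimension at most $k$ then $UP$ has dimension at most $k-2$.

Start with a level whose subcomplex $P$ contains all cells of degree at most $d$. It satisfies (1), and it has dimension at most $k$ for some $k$. Make the diagram nice for this level. Let $P_{\leq i}$ be spanned by $UP$ and the cells of $P$ of degree at most $i$. Then $P_{\leq i}$ has dimension at most $\max(k-2,i)$. Moreover $P_{\leq d}$ satisfies (1), because the cells of $P/P_{\leq d}$ have degree greater than $d$. Realize $P_{\leq d}$ by Lemma \ref{realize}, and repeat the construction with $P_{\leq d}$ in place of $P$.

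After finitely many steps $P$ has dimension at most $d$. Make the diagram nice for its level once more, and put $T=P_{\leq d}$ and $S=P_{\leq d-2}$. The subcomplexes between them are of the form $B_d$ in the proof of Lemma \ref{realize}, so they can all be realized.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
Refine as in Lemma \ref{skeleton}. By further surgeries, realize the finitely many subcomplexes obtained by sums and intersections from the original $C_a$ and the subcomplexes between $S$ and $T$. By (P6), the spaces $F_d$ and $G_d$ have equal dimension on each of them. Note that $E_d(T)=0$.

\textit{Reduction to two degrees.} For $B=C_a\cap C_b$ put $B^\flat=(B\cap T)+S$, which lies between $S$ and $T$. We claim that the maps
\begin{equation}\label{flat}
E_d(B)\leftarrow E_d(B\cap T)\rightarrow E_d(B^\flat)
\end{equation}
are isomorphisms. For $F$ this follows from conditions (1) and (2) of Lemma \ref{skeleton}. Condition (1) also gives $E_d(B+T)=0$, so the first map is onto by (M2). Condition (2) gives $H_{d-1}(B\cap S)=H_d(S)=0$, so the second map is injective by (M3) and (M1). The claim for $G$ follows by comparing dimensions.

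The maps \eqref{flat} are natural in $B$. By Proposition \ref{functor}(3), part (1) of the theorem will follow once we show that $F_d$ and $G_d$ are isomorphic functors on the subcomplexes between $S$ and $T$.

\textit{A description by vectors and covectors.} Let $\cX$ and $\cY$ be the sets of cells of $T/S$ of degree $d$ and $d-1$. We denote a subcomplex between $S$ and $T$ by its pair of subsets $(\cX',\cY')$, and put $V^E=E_d(\emptyset,\cY)$. We have the following.
\begin{itemize}
\item The map $E_d(\emptyset,\cY')\to V^E$ is injective. Apply (M1) to $(\emptyset,\cY')$ and $(\emptyset,\cY\setminus\cY')$, using (M3).
\item The map $E_d(\cX',\cY')\to E_d(\cX',\cY)$ is injective. Apply (M1) to $(\cX',\cY')$ and $(\emptyset,\cY)$.
\item The map $E_d(\emptyset,\cY')\to E_d(\cX',\cY')$ is onto. Apply (M2) to $(\cX',\cY')$ and $(\cX\setminus\cX',\cY)$.
\end{itemize}
Let $Z^E(\cY')\subset V^E$ be the image of $E_d(\emptyset,\cY')$, and let $L^E(\cX')$ be the kernel of $V^E\to E_d(\cX',\cY)$. Their dimensions do not depend on $E$. The space $E_d(\cX',\cY')$ is naturally the image of $Z^E(\cY')$ in $V^E/L^E(\cX')$. The Mayer-Vietoris sequence gives
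\begin{align*}
L^E(\cX'\cup\cX'')&=L^E(\cX')+L^E(\cX'')&&\text{if }\cX'\cap\cX''=\emptyset,\\
Z^E(\cY'\cap\cY'')&=Z^E(\cY')\cap Z^E(\cY'')&&\text{if }\cY'\cup\cY''=\cY.
\end{align*}
In the theory $F$, the space $L^F(\{x\})$ is spanned by the class of $x$, and $Z^F(\cY\setminus\{y\})$ is the kernel of the functional $\langle\partial\,\cdot\,,y\rangle$. So in both theories there is a unique vector $x^E$ spanning $L^E(\{x\})$, and a unique functional $y^E$ with kernel $Z^E(\cY\setminus\{y\})$. Either may be zero. These vectors and functionals determine the functor. The vectors span $V^E$, because $E_d(T)=0$.

\textit{The comparison.} For each $\cX'$, the spans of $\{x^F\mid x\in\cX'\}$ and $\{x^G\mid x\in\cX'\}$ have equal dimension. So the two configurations have the same minimal dependent subsets. Over $\FF$ the vectors of such a subset sum to zero, and these relations generate all linear relations. Hence $x^F\mapsto x^G$ defines an isomorphism $V^F\to V^G$. It remains to check that
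\[
y^G(x^G)=\langle\partial x,y\rangle.
\]
If the right hand side is zero, then $(\{x\},\cY\setminus\{y\})$ is a subcomplex. Its Mayer-Vietoris sequence with $(\emptyset,\cY)$ shows that $x^G\in Z^G(\cY\setminus\{y\})$, as required.

If it is one, then $x^F\neq0$, so $x^G\neq0$. The inclusion $(\emptyset,\cY\setminus\{y\})\subset(\{x\},\cY)$ has acyclic quotient. By Proposition \ref{functor}(4), the space $Z^G(\cY\setminus\{y\})$ injects into $V^G/\langle x^G\rangle$, so it does not contain $x^G$. This proves (1).

\textit{Hyperplanes.} Let $B=C_a$ and $B^\flat=(\cX',\cY')$. Through \eqref{flat}, a non-zero $w\in F_d(B)$ is represented by a vector of $V^F$ outside $L^F(\cX')$. Choose $\cX''\supset\cX'$ maximal such that $L^F(\cX'')$ does not contain this vector. As the $x^F$ span $V^F$, the space $L^F(\cX'')$ is a hyperplane. Put $B''=(\cX'',\cY)$. Then $(B+B'')/B''=B/(B\cap T)$, so $F_d(B+B'')\cong F_d(B'')=\FF$. The kernel of $F_d(B)\to F_d(B+B'')$ is a hyperplane not containing $w$. This proves (2).
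\end{proof}

\chapter{The natural isomorphism}

In this chapter we assemble the isomorphisms of Theorem \ref{lattice} into a natural one, and then discuss the conjugation symmetry.

\section{Rigidity}

An \textit{object} is a triple $\ox=(Y,\s,d)$, where $Y$ is a rational homology sphere and $d$ is congruent modulo $\Z$ to the degrees of $E(Y,\s)$. We put $E(\ox)=E_d(Y,\s)$. An \textit{arrow} $\phi:\ox\to\oy$ is an elementary cobordism of the appropriate degree. For a knot $K\subset Y$ and $\xi$ over $\s$, put
\[
N^E(K,\xi)=\{w\in E(\ox)\mid(w,0)\in R^E_\xi(K)\}.
\]
By Corollary \ref{window}(2), this is the kernel of the arrow $(W_r,\xi)$ for all sufficiently negative $r$.

\begin{lemma}\label{kernels}
Let $\phi_1,\dots,\phi_k$ be arrows with source $\ox$. There is an isomorphism $F(\ox)\to G(\ox)$ carrying $\ker F(\phi_i)$ onto $\ker G(\phi_i)$ for each $i$. Given also an arrow $\phi:\ox\to\oy$ and a pair $(K',\xi')$ at $\oy$, we can require that it carries $F(\phi)^{-1}N^F(K',\xi')$ onto $G(\phi)^{-1}N^G(K',\xi')$.
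\end{lemma}
\begin{proof}
Choose a marked diagram with a level $a$ representing $\ox$. Consider an arrow $(W_r,\xi)$ with source $\ox$ and attaching knot $K$. By Proposition \ref{kernel} and finite dimensionality, there is an $I$ such that in both theories its kernel consists of the elements in position $\xi$ which lie in $\sum_{|j|\leq I}R^E_{\xi+j\lambda_r}$.

Apply Lemma \ref{moves}(1) repeatedly, to $K$ and to its reverse. This adds a chain of levels $a_j$, with $a_0=a$ and $R^E(a_j,a_{j+1})=R^E_{\xi+j\lambda_r}$. The kernel is then determined by relations between levels, in one fixed degree. Do this for each $\phi_i$. Theorem \ref{lattice}(1) gives the first claim.

For the second, move $K'$ off the belt circle of $\phi$ to obtain a knot $K\subset Y$. By Lemma \ref{square} there is a fixed $\xi$ such that, for sufficiently negative $r$, the subspace in question is the kernel of a composite $E(X_r,\fu)\,f_{r,\xi}$. Add a level $b$ representing $(K,\xi)$, and perform the negative surgery on $(a,b)$. This gives a level $n$ with $\rho_{an}=f_{r,\xi}$. Starting from $n$, add a chain of levels for the arrow $(X_r,\fu)$. All the subspaces are now determined by relations between levels, and we apply Theorem \ref{lattice}(1).
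\end{proof}

\begin{defn}
An object $\ox$ is \textit{rigid} if there are finitely many arrows with source $\ox$ whose kernels in $F(\ox)$ are hyperplanes with zero intersection. We call these arrows \textit{witnesses}. It is \textit{strongly rigid} if the hyperplanes can be taken of the form $N^F(K,\xi)$.
\end{defn}

Over $\FF$ a linear functional is determined by its kernel. So for a rigid object there is exactly one isomorphism
\[
\psi_\ox:F(\ox)\rightarrow G(\ox)
\]
which matches the kernels of a given set of witnesses. By uniqueness and Lemma \ref{kernels}, it matches all the subspaces considered in that lemma. In particular it does not depend on the witnesses.

\begin{lemma}\label{strong}
If $\phi:\ox\to\oy$ is an arrow, $\ox$ is rigid and $\oy$ is strongly rigid, then $G(\phi)\psi_\ox=\psi_\oy F(\phi)$.
\end{lemma}
\begin{proof}
Let $N^F(K',\xi')$ be a hyperplane of $F(\oy)$, and let $\ell^E$ be the functional with kernel $N^E(K',\xi')$. Comparing kernels, we have
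\[
\ell^G\,G(\phi)\,\psi_\ox=\ell^F\,F(\phi)=\ell^G\,\psi_\oy\,F(\phi).
\]
The functionals $\ell^G$ span the dual of $G(\oy)$.
\end{proof}

By a \textit{tree} we mean a finite tree whose vertices are labelled by objects and whose edges, oriented arbitrarily, are labelled by arrows. Labels may repeat. A \textit{compatible family} on a tree is a choice of isomorphism $F(\ox)\to G(\ox)$ at each vertex which commutes with the maps of all edges.

Suppose that each vertex of a tree is joined by an equivalence to the corresponding vertex of a second tree of the same shape. Suppose also that these equivalences all point in the same direction, and that the resulting squares commute in both theories. We call two trees \textit{equivalent} if they are related by finitely many such steps. Compatible families on equivalent trees correspond to each other. If a tree contains witnesses for a vertex $\ox$, then the corresponding vertex of an equivalent tree is rigid, and the two maps $\psi$ correspond.

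\begin{lemma}\label{ladder}
Given a tree and a vertex $\ox$, there is an equivalent tree in which the vertex corresponding to $\ox$ is strongly rigid.
\end{lemma}
\begin{proof}
Represent $\ox$ by a level $a$ of a marked diagram. Theorem \ref{lattice}(2) gives a refinement after which the object represented by $a$ is strongly rigid. So it suffices to extend each surgery of this refinement over the tree.

At $\ox$, a surgery is a handle along a knot $K$, with $r=\pm(p+q)+O(1)$ and $A=\pm p+O(1)$. Transport $K$ through the tree one edge at a time, moving it off the attaching circle or the belt circle of that edge. Lemma \ref{square} gives a handle at each vertex and a commutative square for each edge. At every vertex $r$ and $A$ change by constants independent of $p$ and $q$. So for large $p,q$ all these handles are deep, and hence equivalences.
\end{proof}

\begin{prop}\label{tree}
Every tree has a compatible family.
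\end{prop}
\begin{proof}
First let $\phi:\ox\to\oy$ be an arrow between rigid objects. Apply Lemma \ref{ladder} at $\oy$ to the tree formed by $\phi$ and witnesses for its two ends. Lemma \ref{strong} then shows that $G(\phi)\psi_\ox=\psi_\oy F(\phi)$.

Now take any tree. For each of its vertices in turn, apply Lemma \ref{ladder} and then enlarge the tree by witnesses for that vertex. The vertices treated earlier remain rigid. At the end we have a tree equivalent to the original one, all of whose vertices are rigid. The maps $\psi$ form a compatible family on it.
\end{proof}

\section{Invariance and functoriality}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{ladder}, each object $\ox$ is joined to a rigid object by a path of equivalences. Let $\mathcal T_\ox$ be the tree formed by such a path and witnesses for its far end. All compatible families on $\mathcal T_\ox$ agree at the far end, and hence at $\ox$. We define $\Psi_\ox$ to be this common value.

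Given an arrow $\ox\to\oy$, use it to join $\mathcal T_\ox$ and $\mathcal T_\oy$ into one tree. A compatible family on this tree takes the values $\Psi_\ox$ and $\Psi_\oy$. So $\Psi$ commutes with the maps of all elementary cobordisms. Any family with this property is compatible on each $\mathcal T_\ox$, which proves uniqueness. The blow-up of a product is elementary and, for a suitable spin$^c$ structure, induces $U$. So $\Psi$ is $U$-linear.

It remains to treat a general cobordism $W:Y_0\to Y_1$ with $b_1(W)=0$. Choose a handle decomposition with handles of index one, two and three. After a blow-up which does not change the maps, there is at least one two-handle. We only cut along rational homology spheres, so the composition law always has a single term.

Suppose first that there are only two-handles. Their rational linking matrix is non-degenerate. After handleslides all its leading principal minors are non-zero. Then $W$ is a composite of elementary cobordisms, and $\Psi$ commutes with its maps.

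Suppose next that there are no three-handles; we use induction on the number of one-handles. In the level above the one-handles, choose a circle which meets the belt sphere of one of them in a single point, and which avoids the other belt spheres and the attaching circles. It gives a knot in $Y_1$. Attach to this knot a handle $(W_r,\xi)$ with $r<0$ and $(r,\xi)$ deep. This cancels the one-handle, so $\Psi$ commutes with the composite. It also commutes with $f_{r,\xi}$, which is an isomorphism in both theories. Hence it commutes with the maps of $W$.

If there are no one-handles, we argue in the same way, precomposing with deep handles $(V_l,\xi)$ to cancel the three-handles.

In general, since $b_1(W)=0$, some of the attaching circles of the two-handles form a basis of the first rational homology of the level above the one-handles. Attach these two-handles first. This cuts $W$ along a rational homology sphere into a cobordism without three-handles and a cobordism without one-handles.
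\end{proof}

\section{The involution and Manolescu's invariants}

Both theories have conjugation isomorphisms
\[
\iota_*:F(Y,\s)\rightarrow F(Y,\bar\s),\qquad\jmath_*:G(Y,\s)\rightarrow G(Y,\bar\s).
\]
They preserve degrees and intertwine the maps of $(W,\ft)$ and $(W,\bar\ft)$. For $F$ this is Theorem 3.6 of \cite{OStri}; see also \cite{HM}. For $G$ it is a symmetry of the equations; see \cite{Lin1} and \cite{Lin2}.

\begin{proof}[Proof of Theorem \ref{invol}]
The family $\jmath_*^{-1}\circ\Psi_{Y,\bar\s}\circ\iota_*$ has the properties in Theorem \ref{main}. By uniqueness it equals $\Psi_{Y,\s}$.

Now let $\s$ be self-conjugate. The groups $\mathit{HFI}^+(Y,\s)$ and $\HMIt(Y,\s)$ are the homologies of mapping cones, for maps inducing $1+\iota_*$ and $1+\jmath_*$. So the graded dimensions of $\mathit{HFI}^+$ are determined by the kernel and cokernel of $1+\iota_*$. The rank of $Q$ in each degree is that of the natural map from this kernel to this cokernel. The same holds for $\HMIt$ and $\jmath_*$. These numbers classify graded $\FF[Q]/(Q^2)$-modules, so the two modules are isomorphic.

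The correction term $\bar d(Y,\s)$ of \cite{HM} is the least degree of a tower element which is not in the image of $1+\iota_*$, and $\underline d(Y,\s)=-\bar d(-Y,\s)$. As $\Psi$ is a graded module isomorphism intertwining the involutions, the same formulas with $\jmath_*$ give the same numbers.

Finally, consider the Gysin exact sequence from Chapter 4 of \cite{Lin1},
\[
\HMt_k(Y,\s)\stackrel{\pi_*}{\longrightarrow}\HSt_k(Y,\s)\longrightarrow\HSt_{k-1}(Y,\s).
\]
The map $\pi_*$ is induced by $1+\jmath$ on a complex on which $\jmath$ is an involution, so $\pi_*(1+\jmath_*)=0$. It intertwines $U^2$ with the operator $V$ of degree $-4$.

By definition, $2\alpha$ is the bottom degree of one of the three $V$-towers in $\HSt(Y,\s)$. The other two lie in degrees congruent to $2\alpha+1$ and $2\alpha+2$ modulo four. So for $k=2\alpha+4n$ with $n$ large, we have $\HSt_k=\FF$ and $\HSt_{k-1}=0$, and $V^n$ is non-zero on $\HSt_k$. Let $w$ be the generator of $\HMt_k$. By exactness $\pi_*w\neq0$, so
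\[
\pi_*(U^{2n}w)=V^n\pi_*w\neq0.
\]
Thus the tower element $U^{2n}w$, which has degree $2\alpha$, is not in the image of $1+\jmath_*$. This shows that $\bar d(Y,\s)\leq2\alpha(Y,\s)$. Applying this to $-Y$ and using $\alpha(-Y,\s)=-\gamma(Y,\s)$ from \cite{Lin1} gives $2\gamma(Y,\s)\leq\underline d(Y,\s)$. The middle inequality is proved in \cite{HM}.
\end{proof}

\end{document}
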